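\documentclass{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\D}{\nabla}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nm}[1]{[\![#1]\!]}

\title[Ratios of solutions across singular nodal sets]{Ratios of solutions to elliptic equations in divergence form across singular nodal sets}
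\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ and $v$ solve elliptic equations in divergence form, and let $v$ vanish wherever $u$ does. We prove optimal Schauder estimates for $v/u$, of every order and in every dimension. They hold across the singular part of the nodal set, and their constants depend on $u$ only through a doubling exponent. For VMO coefficients we obtain a modulus of continuity for $v/u$ and a lower bound of Hopf--Oleinik type, both governed by the mean oscillation of the coefficients.
\end{abstract}

\maketitle

\section{Introduction}

The boundary Harnack principle compares two solutions that vanish on the same set. This paper concerns the regularity and the nondegeneracy of their ratio when that set is the nodal set $Z(u)=\{u=0\}$ of one of them. Such a set may have singular points, and its nodal domains need not satisfy a Harnack chain condition.

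\subsection{Regularity of ratios}
Mangoubi \cite{Man14} proved a gradient estimate for the ratio of two planar harmonic functions with the same zeros. Logunov and Malinnikova \cite{LogMal15,LogMal16} showed that such ratios are real analytic, and extended the estimate to all dimensions. Their argument relies on division of power series.

For coefficients that are not analytic, the picture is complete near the points of $Z(u)$ where $\D u\ne0$. There the ratio of two solutions of one equation is as smooth as the solutions themselves. This is the higher order boundary Harnack principle; see De Silva and Savin \cite{DeSSav15}, Terracini, Tortone, and Vita \cite{TerTorVit24}, and, for coefficients of Dini mean oscillation, \cite{DonJeoVit24}.

Less is known near the singular set $\{u=|\D u|=0\}$. For Lipschitz coefficients, Lin and Lin \cite{LinLin22} proved that the ratio is H\"older continuous with some exponent. Terracini, Tortone, and Vita \cite{TerTorVit24b,TerTorVit25} obtained $C^{0,\al}$ estimates for every $\al<1$, uniform among solutions of bounded frequency. They also obtained $C^{1,\al}$ estimates in the plane, using quasiconformal maps. This leaves open the Schauder theory across the singular set in dimension $n\ge3$. To our knowledge, even a gradient bound was unknown there, and even for $C^\infty$ coefficients. Our first aim is to settle this problem at every order of differentiability.

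\subsection{Nondegeneracy of ratios}
When $u$ and $v$ have the same sign, one also expects a positive lower bound for $v/u$. Such bounds were proved in \cite{LogMal16} for harmonic functions and in \cite{LinLin22} for Lipschitz coefficients. If $u$ and $v$ solve different equations, a lower bound is a form of the Hopf--Oleinik lemma, so one cannot expect it for merely continuous coefficients.

Dong and Jeon \cite{DonJeo25} quantified this failure at the boundary of a Lipschitz graph domain. They showed that the boundary slope of a solution grows or degenerates at most like $\exp(\pm C\int_r^1\omega(s)\,ds/s)$, where $\omega$ is the mean oscillation of the coefficients and of the gradient of the graph. Our second aim is to show that the same factor controls $v/u$ near an arbitrary nodal set.

\subsection{Main results}
Let $n\ge2$. We consider weak solutions $u,v\in H^1_{\rm loc}(B_1)$ of
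\begin{equation}\label{eq:pde}
\div(A\D u)=0,\qquad \div(\tilde A\D v)=0\qquad\text{in }B_1\subset\R^n,
\end{equation}
where the real matrices $A$ and $\tilde A$ satisfy Condition~\ref{cond:ell}. They need not be symmetric. Solutions are identified with their continuous representatives.

Given a positive integer $N$, we call $u$ \emph{$N$-doubling} in a ball $D$ if $u\not\equiv0$ in $D$ and
\begin{equation}\label{eq:doubling}
\sup_{B_{2r}(x)}|u|\le 2^N\sup_{B_r(x)}|u|\qquad\text{whenever }B_{2r}(x)\subset D.
\end{equation}
For Lipschitz coefficients every nonzero solution is locally doubling; see Corollary~\ref{cor:lip}. For rougher coefficients unique continuation fails \cite{Pli63}, and \eqref{eq:doubling} is a customary hypothesis in the study of nodal sets; see, e.g., \cite{HuaJia23}. It implies that $Z(u)$ has empty interior. We write
$$
H:=\frac{\|v\|_{L^\infty(B_{3/4})}}{\|u\|_{L^\infty(B_{3/4})}}.
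$$

Our first result is the Schauder estimate.

\begin{theorem}\label{thm:Schauder}
Let $k\ge0$ be an integer, $\al\in(0,1)$, and $A,\tilde A\in C^{k,\al}(\overline{B_1})$. Suppose that $u,v$ solve \eqref{eq:pde}, $u$ is $N$-doubling in $B_1$, and $Z(u)\subset Z(v)$. Put $d=k+1$ if $A=\tilde A$, and $d=k$ otherwise. Then $v/u$ extends across $Z(u)$ to a function $w\in C^{d,\al}(B_{1/2})$, and
$$
\|w\|_{C^{d,\al}(B_{1/2})}\le CH,
$$
where $C$ depends only on $n,\la,N,k,\al$, and the $C^{k,\al}$ norms of $A$ and $\tilde A$.
\end{theorem}

\begin{remark}
Both values of $d$ are optimal. When $A=\tilde A$, take $u\equiv1$. When $A\neq\tilde A$, take $A=I$, $u=x_1$, $\tilde A=(1+|x_1|^{k+\al})^{-1}I$, and $v=\int_0^{x_1}(1+|t|^{k+\al})\,dt$. The harmonic pairs $u=e^{jx_1}\cos jx_2$, $v=e^{-jx_1}\cos jx_2$ show that $C$ must depend on $N$.
\end{remark}

We turn to coefficients of vanishing mean oscillation (VMO). Fix $p_0\in(1,\infty)$. With the notation of Definition~\ref{def:osc}, let $\omega:=\omega_{A,p_0}+\omega_{\tilde A,p_0}$ and
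\begin{equation}\label{eq:sigma}
\sigma(r):=\exp\left(C\int_r^1\frac{\omega(s)}s\,ds\right),\qquad \rho(x):=\min\left\{\tfrac14,\ \dist(x,Z(u))\right\}.
\end{equation}
In \eqref{eq:sigma} and in the next two theorems, $C$ and $c$ are positive constants depending only on $n,\la,N,p_0$, and $\omega_{A,1}+\omega_{\tilde A,1}$.

\begin{theorem}\label{thm:VMO}
Let $A,\tilde A$ be of VMO. Suppose that $u,v$ solve \eqref{eq:pde}, $u$ is $N$-doubling in $B_1$, and $Z(u)\subset Z(v)$.
\begin{enumerate}
\item[(i)] If $A=\tilde A$, then $v/u$ has a continuous extension $w$ to $B_{1/2}$, and for distinct $x,y\in B_{1/2}$,
$$
|w(x)|\le CH,\qquad \frac{|w(x)-w(y)|}{|x-y|}\le CH\sigma(|x-y|).
$$
\item[(ii)] In general, $|v(x)/u(x)|\le CH\sigma(\rho(x))$ for $x\in B_{1/2}\setminus Z(u)$.
\item[(iii)] If $\int_0^1\omega(s)\,ds/s<\infty$, then $v/u$ has a continuous extension to $B_{1/2}$. This extension is of class $C^1$ if $A=\tilde A$.
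\end{enumerate}
\end{theorem}

The lower bound needs no doubling assumption on $v$.

\begin{theorem}\label{thm:Hopf}
Let $A,\tilde A$ be of VMO. Suppose that $u,v$ solve \eqref{eq:pde}, $u$ is $N$-doubling in $B_1$, and $uv\ge0$ in $B_1$. Then $Z(u)\subset Z(v)$, and for $x\in B_{1/2}\setminus Z(u)$,
\begin{equation}\label{eq:Hopf}
\frac{v(x)}{u(x)}\ge cH\exp\left(-C\int_{\rho(x)}^1\frac{\omega(s)}s\,ds\right).
\end{equation}
If $A=\tilde A$, then $cH\le v/u\le CH$ in $B_{1/2}\setminus Z(u)$.
\end{theorem}

In the setting of \cite{LinLin22,TerTorVit24b} we obtain the following consequence. Its last assertion extends Mangoubi's estimate to variable coefficients in all dimensions.

\begin{corollary}\label{cor:lip}
Let $A=\tilde A$ be symmetric and Lipschitz. Let $u\not\equiv0$ and $v$ be solutions of \eqref{eq:pde} in $L^2(B_1)$ with $Z(u)\subset Z(v)$. Then, for every $\al\in(0,1)$, the ratio $v/u$ extends to $w\in C^{1,\al}_{\rm loc}(B_1)$, and
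$$
\|w\|_{C^{1,\al}(B_{1/2})}\le CH,
$$
where $C$ depends only on $n,\la,\al,\|\D A\|_{L^\infty}$, and $\|u\|_{L^2(B_1)}/\|u\|_{L^2(B_{1/2})}$. If $A$ is $C^\infty$, so is $w$. If $Z(u)=Z(v)$, then $w$ has no zeros and $|\D\log|w||\le C$ in $B_{1/2}$.
\end{corollary}

\subsection{Structure of the paper}
Section~\ref{sec:prel} contains notation and four preliminary lemmas. Theorems~\ref{thm:Schauder} and \ref{thm:VMO} are proved together in Section~\ref{sec:reg}. Theorem~\ref{thm:Hopf} and Corollary~\ref{cor:lip} are proved in Section~\ref{sec:Hopf}.

The iteration is taken from \cite{DonJeo25}. There the slope of the solution is not bounded in advance. The error from freezing the coefficients is proportional to the current slope, so each scale multiplies the slope by at most $1+C\omega(r)$. We replace the slope by the polynomial $P$ for which $Pu$ best approximates $v$, and we measure all errors relative to the size of $u$ at the current scale.

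The obstacle is that $v-Pu$ is not a solution, and that freezing the coefficients destroys the common nodal set. Lemma~\ref{lem:step} overcomes this. It needs no equation for $v-Pu$. It uses only that this function vanishes on $Z(u)$ and is close to some function with bounded derivatives. Its proof is a blow-up argument in the manner of Simon \cite{Sim97}; blow-up methods were applied to ratios in \cite{TerTorVit24b}. The limit is classified by the division property of harmonic polynomials, due to Brelot and Choquet \cite{BreCho55} and Murdoch \cite{Mur64}, which also underlies \cite{LogMal15}.

\section{Preliminaries}\label{sec:prel}

We write $B_r(x)$ for the open ball of radius $r$ centered at $x$, and $B_r=B_r(0)$. The space of real polynomials of degree at most $d$ is denoted by $\cP_d$. We set
$$
[g]_{x,r}:=\fint_{B_r(x)}|g|,\qquad \nm{g}_{x,r}:=[g]_{x,r}+r[\D g]_{x,r},\qquad m(x,r):=\sup_{B_r(x)}|u|,
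$$
and we omit the center $x$ when it is fixed. A constant is \emph{universal} if it depends only on the quantities listed in the statement being proved. We write $a\lesssim b$ if $a\le Cb$ with a universal $C$.

\begin{condition}\label{cond:ell}
There is $\la\in(0,1]$ such that each coefficient matrix $A$ satisfies $A(x)\xi\cdot\xi\ge\la|\xi|^2$ and $|A(x)\xi|\le\la^{-1}|\xi|$ for all $x\in B_1$ and $\xi\in\R^n$.
\end{condition}

\begin{definition}\label{def:osc}
For $p\in[1,\infty)$ and $0<r\le1$, let
$$
\omega_{A,p}(r):=\sup_{x\in B_1}\left(\fint_{B_r(x)\cap B_1}\Big|A-\fint_{B_r(x)\cap B_1}A\Big|^p\right)^{1/p}.
$$
The matrix $A$ is \emph{of VMO} if $\omega_{A,1}(r)\to0$ as $r\to0$.
\end{definition}

Boundedness of $A$ and inclusion of balls give
\begin{equation}\label{eq:omega}
\omega_{A,p}\lesssim\omega_{A,1}^{1/p}\lesssim1,\qquad \omega_{A,p}(r)\lesssim\omega_{A,p}(s)\quad\text{for }r\le s\le2r.
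\end{equation}
Suppose that $A$ is of VMO and $\div(A\D f)=0$ in $B_r(x)\subset B_1$. Local boundedness and the interior $W^{1,q}$ estimate (see \cite{Kry07}) give, for every $q<\infty$,
\begin{equation}\label{eq:interior}
\sup_{B_{r/2}(x)}|f|+r\left(\fint_{B_{r/2}(x)}|\D f|^q\right)^{1/q}\le C[f]_{x,r},
\end{equation}
with $C=C(n,\la,q,\omega_{A,1})$.

We also use the Remez inequality \cite{BruGan73}. If $D\ge1$, $0\ne P\in\cP_D$, and $B$ is a ball, then
\begin{equation}\label{eq:Remez}
\big|\{x\in B:|P(x)|\le t\sup\nolimits_B|P|\}\big|\le C(n,D)\,t^{1/D}|B|,\qquad 0<t<1.
\end{equation}

\begin{lemma}\label{lem:weight}
If $0<m(r)\le K[u]_r$, then for every $P\in\cP_d$,
$$
c\,m(r)\sup_{B_r}|P|\le[Pu]_r\le m(r)\sup_{B_r}|P|,\qquad c=c(n,d,K)>0.
$$
\end{lemma}

\begin{proof}
The set $\{|u|\ge m(r)/(2K)\}$ occupies at least the fraction $1/(2K)$ of $B_r$. By \eqref{eq:Remez}, $|P|\ge c\sup_{B_r}|P|$ on at least half of this set. The upper bound is obvious.
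\end{proof}

Next is the division property. We include the proof because we need it with a hypothesis on the regular zeros only.

\begin{lemma}\label{lem:division}
Let $U\ne0$ be a polynomial with $\div(A_0\D U)=0$, where $A_0$ is a constant elliptic matrix. If a polynomial $V$ vanishes on $\{U=0,\ \D U\ne0\}$, then $U$ divides $V$.
\end{lemma}

\begin{proof}
After a linear change of variables, $U$ is harmonic. We claim that every nonconstant factor of $U$ changes sign. Suppose that $U=GR$, where $G\ge0$ is nonconstant, and let a star denote the homogeneous part of top degree. Then $U^*=G^*R^*$ is harmonic, $G^*\ge0$, and $\deg R^*<\deg U^*$. Orthogonality of spherical harmonics gives
$$
0=\int_{\partial B_1}U^*R^*=\int_{\partial B_1}G^*(R^*)^2>0,
$$
which is absurd. In particular, $U$ has no repeated irreducible factor. It therefore suffices to show that each irreducible factor $Q$ of $U$ divides $V$.

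Since $Q$ changes sign, we can choose coordinates $(x',x_n)$ so that $Q(x',\cdot)$ changes sign for all $x'$ in a nonempty open set $O$. Write $U=QR$. The polynomial $Q$ divides neither $R$ nor $D_nQ\ne0$, so it does not divide $D_nU$.

Suppose that $Q$ does not divide $V$. By Gauss's lemma, $Q$ and $VD_nU$ are then coprime in $\R(x')[x_n]$. Hence $aQ+bVD_nU=g(x')$ for some polynomials $a,b$, and $g\ne0$. By hypothesis, $VD_nU$ vanishes on $Z(Q)$. Thus $g=0$ on $O$, a contradiction.
\end{proof}

The last two lemmas approximate a solution by a smooth function. The first is the freezing estimate used in \cite{DonJeo25}.

\begin{lemma}\label{lem:freeze}
Let $A$ be of VMO and $\div(A\D f)=0$ in $B_r(x)\subset B_1$. Let $A_0$ be the mean of $A$ over $B_r(x)$. Let $h$ solve $\div(A_0\D h)=0$ in $B_{r/2}(x)$, with $h=f$ on $\partial B_{r/2}(x)$. Then, for $p_0>1$,
$$
\nm{f-h}_{x,r/2}\lesssim\omega_{A,p_0}(r)[f]_{x,r},\qquad \sup_{B_{r/2}(x)}|f-h|\lesssim\omega_{A,2n}(r)[f]_{x,r}.
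$$
\end{lemma}

\begin{proof}
We have $\div(A_0\D(f-h))=\div((A_0-A)\D f)$. Let $1<p_1<p$. The $W^{1,p_1}$ estimate for $A_0$ in a ball, H\"older's inequality, and \eqref{eq:interior} yield
$$
r\left(\fint_{B_{r/2}(x)}|\D(f-h)|^{p_1}\right)^{1/p_1}\lesssim\omega_{A,p}(r)[f]_{x,r}.
$$
For the first bound take $p=p_0$ and use Poincar\'e's inequality. For the second take $p=2n$, $p_1>n$, and use Morrey's inequality.
\end{proof}

The second lemma is in the spirit of Han's pointwise Schauder estimates \cite{Han00}. It allows the degree of the polynomial to exceed the smoothness of the solution.

\begin{lemma}\label{lem:poly}
Let $A\in C^{k,\al}(\overline{B_1})$, and let $J\ge0$ be an integer. There is a universal $r_*>0$ with the following property. Suppose that $x\in B_{1/2}$, $0<r\le R\le r_*$, $\div(A\D f)=0$ in $B_R(x)$, and
$$
[f]_{x,s}\le F\,(s/r)^J\qquad\text{for }r\le s\le R.
$$
Then there is $T\in\cP_{J+k+1}$ such that $\nm{f-T}_{x,r/4}\lesssim(r/R)^{k+\al}F$.
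\end{lemma}

\begin{proof}
Let $\hat A$ be the Taylor polynomial of $A$ of degree $k$ at $x$. It is uniformly elliptic in $B_{r_*}(x)$ if $r_*$ is small. Put $s_l=2^lr$ for $0\le l\le L$, where $R/2<s_L\le R$. Let $h_l$ solve $\div(\hat A\D h_l)=0$ in $B_{s_l/2}(x)$ with boundary values $f$.

Since $|A-\hat A|\lesssim s_l^{k+\al}$ in this ball, the energy estimate and \eqref{eq:interior} give
$$
\nm{f-h_l}_{s_l/2}\lesssim s_l^{k+\al}[f]_{s_l}\le 2^{l(J+k+\al)}(r/R)^{k+\al}F.
$$
Set $g_l=h_l-h_{l+1}$ for $l<L$, and $g_L=h_L$. Then $g_l$ solves the equation with matrix $\hat A$ in $B_{s_l/2}(x)$, and
$$
[g_l]_{s_l/2}\lesssim2^{l(J+k+\al)}(r/R)^{k+\al}F.
$$
For $l=L$ we used that $2^Lr/R>1/2$.

Let $T_l$ be the Taylor polynomial of $g_l$ of degree $J+k+1$ at $x$. Interior estimates for smooth coefficients give
$$
\nm{g_l-T_l}_{r/4}\lesssim2^{-l(J+k+2)}[g_l]_{s_l/2}\lesssim 2^{-l}(r/R)^{k+\al}F.
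$$
Since $f=(f-h_0)+\sum_lg_l$ in $B_{r/2}(x)$, we may take $T=\sum_lT_l$.
\end{proof}

\section{Proofs of main theorems}

\subsection{Proofs of Theorems~\ref{thm:Schauder} and \ref{thm:VMO}}\label{sec:reg}

For a function $z$ and an integer $d\ge0$, define the excess
$$
E_z(x,r):=\frac1{m(x,r)}\inf_{P\in\cP_d}[z-Pu]_{x,r}.
$$
It does not change when a multiple $Pu$ with $P\in\cP_d$ is subtracted from $z$. We begin with an approximate division lemma, in which all balls are centered at the origin.

\begin{lemma}\label{lem:step}
Let $d\ge0$, $\be\in(0,1)$, $K\ge1$, and $M:=N+d$. There exist $\ka\in(0,1/4]$ with $\ka^\be\le1/2$, and $\de\in(0,1)$, depending only on $n,\la,N,d,\be,K$, such that the following holds. Let $u,z\in C(B_1)\cap W^{1,1}_{\rm loc}(B_1)$ satisfy:
\begin{enumerate}
\item[(a)] $m(1)=1$, and $m(2r)\le2^Nm(r)$ and $m(r)\le K[u]_r$ for $0<r\le1/2$;
\item[(b)] $z=0$ on $Z(u)$;
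\item[(c)] there are functions $U,V$ with $C^{M+1}(\overline{B_{1/4}})$ norms at most $K$ such that
$$
\sup_{B_{1/4}}|u-U|\le\de,\qquad\nm{u-U}_{1/4}\le\de,\qquad\nm{z-V}_{1/4}\le\de,
$$
and $\div(A_0\D U)=0$ in $B_{1/4}$ for a constant matrix $A_0$ satisfying Condition~\ref{cond:ell}.
\end{enumerate}
Then $E_z(\ka)\le\ka^{d+\be}$.
\end{lemma}

\begin{proof}
Suppose not. Then for every large $j$ there is a counterexample with $\ka=2^{-j}$ and $\de=\ka^{n+M+1}$. We mostly suppress the index $j$.

\medskip\noindent\emph{Step 1. Choice of the scale.}
Fix $\g\in(\be,1)$. Let $\Theta$ be the maximum of $s^{-d-\g}E_z(s)$ over the dyadic numbers $s\in[\ka,1/4]$, and let it be attained at $s=\tau$. Then $\Theta\ge\ka^{\be-\g}\to\infty$. By (a) and (c), $m(s)\ge s^N$ and $E_z(s)\lesssim s^{-n-N}$ for dyadic $s\le1/4$. Hence $\tau\to0$.

Let $P_s$ attain the infimum in $E_z(s)$. Lemma~\ref{lem:weight} and (a) give
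$$
\sup_{B_s}|P_s-P_{2s}|\lesssim\Theta s^{d+\g}\qquad\text{for dyadic }s\in[\tau,1/8].
$$
For $P\in\cP_d$ and $t\ge s$ we have $\sup_{B_t}|P|\lesssim(t/s)^d\sup_{B_s}|P|$. Summing over $s$, we find that $\sup_{B_t}|P_\tau-P_t|\lesssim\Theta t^{d+\g}$ for dyadic $t\in[\tau,1/4]$. Consequently,
\begin{equation}\label{eq:growth}
[z-P_\tau u]_t\lesssim\Theta t^{d+\g}m(t),\qquad\sup_{B_{1/4}}|P_\tau|\lesssim\Theta.
\end{equation}
Define
$$
\hat u_j(y):=\frac{u(\tau y)}{m(\tau)},\qquad\hat z_j(y):=\frac{(z-P_\tau u)(\tau y)}{\Theta\tau^{d+\g}m(\tau)}.
$$
Then $\hat z_j=0$ on $Z(\hat u_j)$ and $\sup_{B_1}|\hat u_j|=1$. Moreover,
\begin{equation}\label{eq:blowup}
\inf_{P\in\cP_d}[\hat z_j-P\hat u_j]_1=1,\qquad[\hat z_j]_R\lesssim R^{d+\g}\sup_{B_R}|\hat u_j|
\end{equation}
for dyadic $R\in[1,1/(4\tau)]$.

\medskip\noindent\emph{Step 2. The limits are polynomials.}
Let $U^\circ,V^\circ$ be the Taylor polynomials of $U,V$ of degree $M$ at $0$. Note that $\div(A_0\D U^\circ)=0$. Fix $R\ge1$. Since $\de\le\tau^{n+M+1}$, assumption (c) gives, for large $j$,
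$$
\sup_{B_{R\tau}}|u-U^\circ|+\nm{u-U^\circ}_{R\tau}+\nm{z-V^\circ}_{R\tau}\le C_R\,\tau^{M+1}.
$$
Recall that $m(\tau)\ge\tau^N$ and $\Theta\ge1$, and use the second bound in \eqref{eq:growth}. We see that $\hat u_j$ differs from the corresponding rescaling of $U^\circ$ by at most $C_R\tau^{d+1}$ in $L^\infty(B_R)$. Likewise, $\hat z_j$ differs from the corresponding rescaling of $V^\circ-P_\tau U^\circ$ by at most
$$
C_R\,\tau^{M+1-N-d-\g}=C_R\,\tau^{1-\g}
$$
in $W^{1,1}(B_R)$.

These rescaled polynomials have bounded degree and are bounded in $L^1(B_1)$. Along a subsequence, therefore, $\hat u_j\to U_\infty$ locally uniformly and $\hat z_j\to V_\infty$ in $W^{1,1}_{\rm loc}(\R^n)$, where $U_\infty$ and $V_\infty$ are polynomials. Furthermore, $U_\infty\ne0$ solves an elliptic equation with constant coefficients.

\medskip\noindent\emph{Step 3. $V_\infty$ vanishes at the regular zeros of $U_\infty$.}
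Near such a zero we may assume that $D_nU_\infty>0$ and that $Z(U_\infty)$ is the graph of a smooth function $g$ over a small ball $O\subset\R^{n-1}$. For small $\eta>0$, put
$$
S_\eta=\{(y',y_n):y'\in O,\ |y_n-g(y')|<\eta\}.
$$
For large $j$, the function $\hat u_j$ changes sign on every vertical segment of $S_\eta$. Hence $\hat z_j$ has a zero on each such segment. It is absolutely continuous on almost every one of them, so
$$
\frac1{2\eta}\int_{S_\eta}|\hat z_j|\le\int_{S_\eta}|D_n\hat z_j|.
$$
Letting $j\to\infty$ and then $\eta\to0$, we get $V_\infty(y',g(y'))=0$ for $y'\in O$.

\medskip\noindent\emph{Step 4. Conclusion.}
By Lemma~\ref{lem:division}, $V_\infty=QU_\infty$ for some polynomial $Q$. The second part of \eqref{eq:blowup} gives $\deg V_\infty\le d+\g+\deg U_\infty$. Since $\g<1$, we have $Q\in\cP_d$. But $[\hat z_j-Q\hat u_j]_1\to0$, which contradicts the first part of \eqref{eq:blowup}.
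\end{proof}

We now treat the two theorems together, distinguishing two cases.

\smallskip
\noindent\emph{Case S} (Theorem~\ref{thm:Schauder}). Here $A,\tilde A\in C^{k,\al}$. In this case we set $\omega(r):=r^\al$ and $\be:=(1+\al)/2$.

\noindent\emph{Case V} (Theorem~\ref{thm:VMO}). Here $A,\tilde A$ are of VMO and $\omega$ is as in \eqref{eq:sigma}. We set $k:=0$ and $\be:=1/2$.
\smallskip

In both cases $d:=k+\iota$ with $\iota\in\{0,1\}$, and $\iota=1$ is allowed only when $A=\tilde A$. In this subsection we use the doubling condition and the inclusion $Z(u)\subset Z(v)$ only in $B_{3/4}$. We may assume that $v\not\equiv0$ in $B_{3/4}$, and we normalize
$$
\|u\|_{L^\infty(B_{3/4})}=\|v\|_{L^\infty(B_{3/4})}=1.
$$

Fix $x\in B_{1/2}$. By \eqref{eq:doubling} and \eqref{eq:interior},
\begin{equation}\label{eq:reverse}
m(x,r)\le2^Nm(x,r/2)\lesssim[u]_{x,r},\qquad 0<r\le1/8.
\end{equation}
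Thus Lemma~\ref{lem:weight} applies on all these balls.

Let $\ka,\de$ be given by Lemma~\ref{lem:step}, for a universal $K$ specified in the next proof. By \eqref{eq:omega}, we can choose a universal $r_0\le1/16$ so small that the following holds for $r\le r_0$: Lemma~\ref{lem:freeze}, applied to $u$ in $B_r(x)$, gives a function $h_u$ with
\begin{equation}\label{eq:hu}
\sup_{B_{r/4}(x)}|u-h_u|+\nm{u-h_u}_{r/4}\le\de\,m(r).
\end{equation}
In Case S we also require $r_0\le r_*$, with $r_*$ from Lemma~\ref{lem:poly}. Put
$$
r_i:=\ka^ir_0,\qquad m_i:=m(r_i),\qquad\omega_i:=\omega(r_i),\qquad E_i:=E_v(r_i),\qquad e_i:=r_i^{-d}E_i.
$$
Let $P_i\in\cP_d$ attain the infimum in $E_i$. Writing $\|P\|:=\sum_{|\mu|\le d}|D^\mu P(x)|$, we set
$$
Y_i:=\max_{0\le j\le i}\big(\|P_j\|+e_j\big).
$$
Applying \eqref{eq:doubling} along a chain of balls of radius $r_0$ shows that $m_0\gtrsim1$. Hence $Y_0\lesssim1$. Lemma~\ref{lem:weight} on $B_{r_{i+1}}(x)$ gives
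\begin{equation}\label{eq:increment}
|D^\mu(P_{i+1}-P_i)(x)|\lesssim r_i^{d-|\mu|}(e_i+e_{i+1}),\qquad|\mu|\le d.
\end{equation}

\begin{lemma}\label{lem:excess}
For every $i\ge0$,
\begin{equation}\label{eq:excess}
e_{i+1}\le\ka^\be e_i+C\omega_iY_i,
\end{equation}
where $C$ is universal.
\end{lemma}

\begin{proof}
Write $r=r_i$ and $a_0=\iota P_i(x)$, and set
$$
f:=v-a_0u,\qquad Q:=P_i-a_0,\qquad z:=v-P_iu=f-Qu.
$$
Then $\div(\tilde A\D f)=0$, because $a_0=0$ unless $A=\tilde A$. Also, $z=0$ on $Z(u)$ and $[z]_r=E_im_i$. We have
\begin{equation}\label{eq:sizes}
\sup_{B_r(x)}\big(|Q|+r|\D Q|\big)\lesssim r^\iota Y_i,\qquad[f]_{r_j}\lesssim r_j^\iota Y_i\,m_j\quad(0\le j\le i).
\end{equation}
Only the second bound with $\iota=1$ needs comment. In that case $d\ge1$, so \eqref{eq:increment} gives $|P_j(x)-P_i(x)|\lesssim r_jY_i$. Hence $|P_j-a_0|\lesssim r_jY_i$ in $B_{r_j}(x)$. Since $f=(v-P_ju)+(P_j-a_0)u$, the bound follows.

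We claim that there is a smooth function $V$ such that, with $\eta:=C_*\omega_ir^dY_i$,
\begin{equation}\label{eq:V}
\nm{z-V}_{r/4}\le\eta\,m_i,\qquad\sum_{l=0}^{M+1}r^l\sup_{B_{r/4}(x)}|D^lV|\le K_0(E_i+\eta)\,m_i.
\end{equation}
Here $C_*$ and $K_0$ are universal, and $K_0$ does not depend on $\ka,\de,r_0$.

\emph{Case V.} Let $h_u,h_f$ be given by Lemma~\ref{lem:freeze} in $B_r(x)$, and let $L_0,\tilde L_0$ be the corresponding operators with constant coefficients. Put $V=h_f-Qh_u$. Lemma~\ref{lem:freeze} and \eqref{eq:sizes} give
$$
\nm{z-V}_{r/2}\lesssim\omega_ir^dY_im_i.
$$
If $\iota=0$, then $Q$ is constant. If $\iota=1$, then $Q$ is affine, $\tilde L_0=L_0$, and $L_0(Qh_u)$ is a directional derivative of $h_u$. In both situations $\tilde L_0L_0V=0$ in $B_{r/2}(x)$. Interior estimates for this fourth order elliptic equation bound the sum in \eqref{eq:V} by a multiple of $[V]_{r/2}\le2^n[z]_r+\nm{z-V}_{r/2}$. The multiple depends only on $n,\la,M$. This proves \eqref{eq:V}.

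\emph{Case S.} By \eqref{eq:doubling} and \eqref{eq:sizes}, for $r\le s\le r_0$,
$$
[u]_s\lesssim m_i(s/r)^{N+1},\qquad[f]_s\lesssim r^\iota Y_im_i(s/r)^{N+1}.
$$
Lemma~\ref{lem:poly} with $R=r_0$ provides $T_u,T_f\in\cP_{N+k+2}$ such that
$$
\nm{u-T_u}_{r/4}\lesssim r^{k+\al}m_i,\qquad\nm{f-T_f}_{r/4}\lesssim r^{k+\al+\iota}Y_im_i.
$$
Put $V=T_f-QT_u$. Then $\nm{z-V}_{r/4}\lesssim r^{d+\al}Y_im_i$. Since $V\in\cP_{N+k+2+d}$, the sum in \eqref{eq:V} is bounded by a multiple of $[V]_{r/4}\le4^n[z]_r+\nm{z-V}_{r/4}$. The multiple depends only on $n,N,k$. This proves \eqref{eq:V} in this case too.

To finish, let $a:=E_i+\eta/\de$. If $a=0$, then $E_{i+1}=0$ and there is nothing to prove. Otherwise we apply Lemma~\ref{lem:step} to the functions
$$
\frac{u(x+r\,\cdot)}{m_i},\qquad\frac{z(x+r\,\cdot)}{am_i},
$$
with approximants $h_u(x+r\,\cdot)/m_i$ and $V(x+r\,\cdot)/(am_i)$. Its hypotheses follow from \eqref{eq:reverse}, \eqref{eq:hu}, and \eqref{eq:V}. We only need $K$ to exceed $K_0$, the constant in \eqref{eq:reverse}, and the interior $C^{M+1}$ bound for the rescaled $h_u$. None of these three depends on $\ka,\de,r_0$, so $K$ can indeed be fixed first. The lemma gives $E_{i+1}\le\ka^{d+\be}a$, which is \eqref{eq:excess}.
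\end{proof}

The next proposition is the multiplicative iteration of \cite{DonJeo25} in the present setting.

\begin{proposition}\label{prop:growth}
For $0\le i\le j$,
\begin{equation}\label{eq:product}
Y_j\lesssim Y_i\prod_{l=i}^{j-1}(1+C\omega_l).
\end{equation}
In particular, $Y_j\lesssim\exp\big(C\int_{r_j}^1\omega(s)\,ds/s\big)$ and $Y_j\lesssim2^{j-i}Y_i$.
\end{proposition}

\begin{proof}
By \eqref{eq:increment}, $\|P_{i+1}-P_i\|\le C_1(e_i+e_{i+1})$ with a universal $C_1\ge1$. Let $\Phi_i:=\|P_i\|+3C_1e_i$ and $\Phi_i^*:=\max_{j\le i}\Phi_j$, so that $Y_i\le\Phi_i^*\le3C_1Y_i$. Since $\ka^\be\le1/2$, Lemma~\ref{lem:excess} gives
$$
\Phi_{i+1}\le\|P_i\|+C_1e_i+4C_1e_{i+1}\le\Phi_i+C\omega_iY_i.
$$
Hence $\Phi^*_{i+1}\le(1+C\omega_i)\Phi_i^*$, which proves \eqref{eq:product}.

By \eqref{eq:omega}, $\omega_l\lesssim\int_{r_l}^{2r_l}\omega(s)\,ds/s$. Together with $Y_0\lesssim1$, this gives the first consequence. The second holds because $\omega$ is bounded and the number of indices $l$ with $C\omega_l>1$ is universally bounded.
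\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Schauder} and Theorem~\ref{thm:VMO}(iii)]
In both statements $\sum_l\omega_l<\infty$, and we let the constants depend on this sum. Proposition~\ref{prop:growth} gives $Y_i\lesssim1$. Then \eqref{eq:excess} yields
$$
e_j\lesssim\bar e_j:=\ka^{j\be}+\sum_{l<j}\ka^{(j-l)\be}\omega_l.
$$
The sequence $\bar e_j$ is summable and independent of $x$. Put $\e(r):=\sum_{j\ge i}\bar e_j$ for $r_{i+1}<r\le r_i$. Then $\e$ is nondecreasing and $\e(0+)=0$. In Case S we have $\e(r)\lesssim r^\al$, because $\be>\al$.

By \eqref{eq:increment}, the polynomials $P_i$ converge to some $P^x\in\cP_d$. It satisfies $\|P^x\|\lesssim1$ and $\sup_{B_{r_i}(x)}|P^x-P_i|\lesssim r_i^d\e(r_i)$. Therefore
\begin{equation}\label{eq:expansion}
[v-P^xu]_{x,r}\lesssim r^d\e(r)\,m(x,r),\qquad0<r\le r_0.
\end{equation}
Define $w(x):=P^x(x)$. Letting $r\to0$ in \eqref{eq:expansion} shows that $v=wu$ in $B_{1/2}$.

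Let $x,y\in B_{1/2}$ with $0<r:=|x-y|\le r_0/2$. Then $B_r(y)\subset B_{2r}(x)$ and $m(x,2r)\le m(y,4r)\lesssim m(y,r)$. From \eqref{eq:expansion} at $x$ and at $y$, and from Lemma~\ref{lem:weight}, we obtain $\sup_{B_r(y)}|P^x-P^y|\lesssim r^d\e(2r)$. Hence
$$
|D^\mu P^x(y)-D^\mu P^y(y)|\lesssim|x-y|^{d-|\mu|}\,\e(2|x-y|),\qquad|\mu|\le d.
$$
By the converse of Taylor's theorem, $w\in C^d(B_{1/2})$ and $D^\mu w(x)=D^\mu P^x(x)$. These derivatives are bounded, and those of order $d$ have modulus of continuity $C\e(2r)$ for $r\le r_0/2$. This proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:VMO}(i) and (ii)]
For (i), take $d=\iota=1$. By \eqref{eq:increment}, Proposition~\ref{prop:growth}, and $\ka\le1/4$,
$$
\sum_{j\ge i}|P_{j+1}(x)-P_j(x)|\lesssim\sum_{j\ge i}r_jY_j\lesssim r_iY_i.
$$
Thus $w(x):=\lim_jP_j(x)$ exists and $|w(x)|\lesssim1$. Also, $|P_i-w(x)|\lesssim r_iY_i$ in $B_{r_i}(x)$. It follows that
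$$
[v-w(x)u]_{x,r}\lesssim r\sigma(r)\,m(x,r),\qquad0<r\le r_0.
$$
Since $r\sigma(r)\to0$, we have $v=wu$. Comparing two points as in the previous proof gives $|w(x)-w(y)|\lesssim|x-y|\sigma(|x-y|)$ for $|x-y|\le r_0/2$. For larger distances this follows from $|w|\lesssim1$.

For (ii), take $d=\iota=0$. Let $x\in B_{1/2}\setminus Z(u)$, and let $i$ be the smallest index with $2r_i\le\rho(x)$. Then $r_i\gtrsim\rho(x)$, and $u$ has a strict sign in $B_{2r_i}(x)$. The Harnack inequality gives $m_i\lesssim|u(x)|$. By \eqref{eq:interior} and Proposition~\ref{prop:growth},
$$
|v(x)|\lesssim[v]_{x,r_i}\le(E_i+\|P_i\|)\,m_i\le Y_im_i\lesssim\sigma(\rho(x))\,|u(x)|.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Hopf}}\label{sec:Hopf}

The plan is to exchange the roles of $u$ and $v$. For this we show that the sign condition transfers the doubling property from $u$ to $v$. Results of this kind were obtained by other arguments in \cite{LogMal16,LinLin22}, for harmonic functions and for Lipschitz coefficients.

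\begin{lemma}\label{lem:transfer}
Under the assumptions of Theorem~\ref{thm:Hopf}, either $v\equiv0$ in $B_{3/4}$, or $v$ is $N'$-doubling in $B_{3/4}$ with a universal $N'$.
\end{lemma}

\begin{proof}
Put $\Lambda:=7/\la$ and $\tilde m(x,r):=\sup_{B_r(x)}|v|$.

\medskip\noindent\emph{Step 1. Constant coefficients.}
Let $0\ne U\in\cP_N$. Let $V$ solve $\div(A_0\D V)=0$ in $B_\Lambda$, where $A_0$ is constant and satisfies Condition~\ref{cond:ell}. Suppose that $UV\ge0$ in $B_\Lambda$. We claim that
\begin{equation}\label{eq:exact}
\sup_{B_2}|V|\le C_0\sup_{B_1}|V|,\qquad C_0=C_0(n,\la,N).
\end{equation}

Let $S$ be the symmetric part of $A_0$, so that $V$ is harmonic in the variable $y=S^{-1/2}x$. Put $D_s=\{|y|<s\}$ and $R=2\la^{-1/2}$. Then $B_2\subset D_R$ and $\overline{D_{2R}}\subset B_\Lambda$. Normalize $\sup_{D_{2R}}|U|=1$.

Homogeneous harmonic polynomials in $y$ of degree larger than $N$ are orthogonal to $U$ on every sphere $\{|y|=s\}$. So, if $T$ is the Taylor polynomial of $V$ of degree $N$ at $0$, then
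$$
\int_{D_{2R}}|UV|=\int_{D_{2R}}UV=\int_{D_{2R}}UT\lesssim\sup_{B_1}|V|.
$$
Let $q=1/(2N+1)$. Harmonic functions satisfy the $L^q$--$L^\infty$ estimate for every $q>0$ \cite[Section~9]{FefSte72}. This estimate, H\"older's inequality, and \eqref{eq:Remez} give
$$
\sup_{D_R}|V|^q\lesssim\int_{D_{2R}}|V|^q\le\Big(\int_{D_{2R}}|UV|\Big)^q\Big(\int_{D_{2R}}|U|^{-\frac1{2N}}\Big)^{1-q}\lesssim\Big(\int_{D_{2R}}|UV|\Big)^q.
$$
The last two displays prove \eqref{eq:exact}.

\medskip\noindent\emph{Step 2. Small scales.}
We claim that for every $\e>0$ there is $r_\e>0$, depending only on $\e$ and the universal quantities, such that
\begin{equation}\label{eq:three}
\tilde m(x,2r)\le C_0\,\tilde m(x,r)+\e\,\tilde m(x,\Lambda r),\qquad x\in B_{7/8},\quad0<r\le r_\e.
\end{equation}
Otherwise there are counterexamples $A_j,\tilde A_j,u_j,v_j,x_j$, with the same universal quantities, at radii $t_j\to0$. Rescale $B_{t_j}(x_j)$ to $B_1$, and normalize so that $\sup_{B_1}|u_j|=\sup_{B_\Lambda}|v_j|=1$.

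By the VMO assumption, a subsequence of the rescaled matrices converges in $L^2_{\rm loc}$ to constant matrices. By \eqref{eq:doubling}, $\sup_{B_R}|u_j|\le(2R)^N$ for each $R\ge1$ and all large $j$. The De Giorgi and Caccioppoli estimates give locally uniform limits $U$ in $\R^n$ and $V$ in $B_\Lambda$, which solve the limiting equations. By Liouville's theorem, $0\ne U\in\cP_N$. Moreover, $UV\ge0$ and $\sup_{B_2}|V|\ge C_0\sup_{B_1}|V|+\e$. This contradicts \eqref{eq:exact}.

\medskip\noindent\emph{Step 3. Absorption.}
Let $\theta:=1-1/(2\Lambda)\ge13/14$. Choose $J\ge1$ with $C_0\theta^J\le1/4$, and then $\e:=2^{-J-2}$. This order of choices is possible because $C_0$ does not depend on $\e$.

Let $x_0\in B_{3/4}$ and $0<R\le\min\{r_\e,1/8\}$, and put $g(t):=\tilde m(x_0,R-t)$. Given $0<t\le3R/4$, let $r=t/(2\Lambda)$. Every point of $B_{R-\theta t}(x_0)$ lies in a ball $B_{2r}(x)$ with $|x-x_0|\le R-t-r$. For such $x$,
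$$
B_r(x)\subset B_{R-t}(x_0),\qquad B_{\Lambda r}(x)\subset B_{R-t/2}(x_0).
$$
Hence \eqref{eq:three} gives $g(\theta t)\le C_0g(t)+\e g(t/2)$. The bounded function $G(t):=t^Jg(t)$ therefore satisfies
$$
G(\theta t)\le\tfrac14G(t)+\tfrac14G(t/2),\qquad0<t\le3R/4.
$$
It follows that the supremum of $G$ over $(0,3R/4]$ equals its supremum over $[3\theta R/4,3R/4]$. As $3\theta/4>5/8$, we get $G(R/4)\le R^Jg(5R/8)$. In other words,
$$
\tilde m(x_0,3R/4)\le4^J\,\tilde m(x_0,3R/8).
$$
This is the doubling inequality for all centers in $B_{3/4}$ and all radii up to a universal $t_0>0$. Applying it along chains of balls of radius $t_0$ gives $\sup_{B_{3/4}}|v|\lesssim\tilde m(x_0,t_0)$, which covers the larger radii.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Hopf}]
Suppose that $u(x)=0$ and $v(x)\ne0$. Since $uv\ge0$, the solution $u$ does not change sign near $x$. By the strong maximum principle it vanishes near $x$, which contradicts \eqref{eq:doubling}. Hence $Z(u)\subset Z(v)$.

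If $v\equiv0$ in $B_{3/4}$, then $H=0$ and the estimates are trivial. Otherwise $v$ is $N'$-doubling in $B_{3/4}$ by Lemma~\ref{lem:transfer}. The argument just given then shows that $Z(u)$ and $Z(v)$ coincide in $B_{3/4}$. In particular, they define the same function $\rho$ on $B_{1/2}$.

Section~\ref{sec:reg} used the doubling condition and the inclusion of nodal sets only in $B_{3/4}$. So Theorem~\ref{thm:VMO} applies with $u$ and $v$ exchanged, and with $1/H$ in place of $H$. Part (ii) gives $0<u/v\le CH^{-1}\sigma(\rho)$ in $B_{1/2}\setminus Z(u)$, which is \eqref{eq:Hopf}. If $A=\tilde A$, part (i) applied to both $v/u$ and $u/v$ gives the two-sided bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lip}]
The frequency estimate of Garofalo and Lin \cite{GarLin86}, with the three-ball inequality it implies, shows that $u$ is $N$-doubling in $B_s$ for each $s<1$. Here $N$ depends only on $s,n,\la,\|\D A\|_{L^\infty}$, and $\|u\|_{L^2(B_1)}/\|u\|_{L^2(B_{1/2})}$. The regularity assertions follow from Theorem~\ref{thm:Schauder}, applied in small balls and combined by a covering argument.

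If $Z(u)=Z(v)$, then $v\not\equiv0$, and $u/v$ also has a continuous extension. Hence $w$ has no zeros, and we may assume that $w>0$. Theorems~\ref{thm:Schauder} and \ref{thm:Hopf} give $|\D w|\le Cw$ at the center of each small ball. The constant does not depend on $v$, which proves the last assertion.
\end{proof}

\end{document}
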